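\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Absence of Limit Laws for\\ Horocycle Integrals in the Principal Series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bufetov and Forni conjectured that the normalized ergodic integrals of the horocycle flow on a compact hyperbolic surface have no limit distribution when the principal series governs their growth. We prove this for all real analytic functions on every compact surface, for an open dense set of smooth functions, and for all smooth functions if the spectral parameters of the surface are rationally independent. We also rule out a functional limit theorem, for all smooth functions and all compact surfaces. The main step concerns the antiderivatives of automorphic distributions: the points at which they attain their maxima form sets of box dimension zero.
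\end{abstract}

\section{Introduction}

The geodesic flow on a compact hyperbolic surface obeys the central limit theorem \cite{Si}. The horocycle flow in general does not, and one would like to know which law, if any, takes the place of the Gaussian. Let $\G$ be a cocompact lattice in $G=PSL(2,\R)$, and $f$ a smooth real function of mean zero on $M=\G\backslash G$. When $x$ is drawn from the invariant probability measure,
\begin{equation}\label{IT}
I_T(x)\ =\ \int_0^T f(xn_u)\,du\,,\qquad n_u=\begin{pmatrix}1&u\\0&1\end{pmatrix},
\end{equation}
becomes a random variable. Furstenberg \cite{Fu} proved that $I_T=o(T)$, Burger \cite{Bu} saved a power of $T$, and Flaminio and Forni \cite{FF} found an expansion indexed by the eigenvalues of the Casimir operator. If its leading term belongs to the complementary series, then $I_T/\|I_T\|_2$ converges in law to a compactly supported distribution. This is a theorem of Bufetov and Forni \cite{BF}.

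The principal series, by which we shall mean the eigenvalues $\frac14+\nu^2$ with $\nu>0$, behaves differently. It dominates, for instance, for a typical function on any surface whose first Laplace eigenvalue exceeds $\frac14$. In this situation Bufetov and Forni show that the law of $T^{-1/2}I_T$ is asymptotic to that of a sum
\begin{equation}\label{moving}
X_t(x)\ =\ {\sum}_\nu\,\Re\bigl(e^{i\nu t}\phi_\nu(x,1)\bigr)\,,\qquad t=\log T\,,
\end{equation}
and they conjecture that no limit distribution exists \cite[\S1.1]{BF}. The oscillating factors do not decide the matter, since after division by their standard deviations the $X_t$ might all have the same law. Bufetov and Forni obtained conditional results on this possibility. Ravotti \cite{Rav}, who found explicit formulas for the terms in (\ref{moving}), records its exclusion as an open problem. We know of no function for which the conjecture had been verified.

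We shall prove the conjecture for {\em every real analytic function, on every compact surface}. No centering and no scaling will make the $I_T$ converge to a non-constant limit. The same holds for an open dense set of smooth functions, and for {\em every smooth function} if the parameters $\nu$ of the surface, listed with multiplicity, are linearly independent over $\Q$. Without any of these hypotheses, we show that the processes $u\mapsto I_{uT}/\|I_T\|_2$ do not converge. For the single variable $I_T$ we fall short of the full $C^\infty$ statement: on a surface with rational relations among the $\nu$, a nowhere dense set of non-analytic functions remains undecided.

Our argument examines the law of $X_t$ near the upper end of its support. The functions $u\mapsto\phi_\nu(x,u)$ are antiderivatives of automorphic distributions, and as rough as Brownian paths. A point at which $X_t$ is largest corresponds to a trough and a peak of such a path. It turns out that troughs and peaks are too scarce to move with $t$. If the law were constant, one of them would therefore persist while the phases $\nu t$ run through all their values, and automorphy forbids this.

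The paper is arranged as follows. Section \ref{autosec} constructs the $\phi_\nu$ and states the main result, theorem \ref{main}. In section \ref{peaksec} we prove that the peaks have dimension zero, and in section \ref{topsec} we deduce the analytic case. Section \ref{smoothsec} treats smooth functions. Some comments on the scope of the results close the paper.

Two earlier ideas deserve mention. Integrating the automorphy relation by parts shows that an antiderivative reproduces itself locally, up to a smoother error. This technique was used by Duistermaat \cite{Du} for Riemann's function, and by Miller and Schmid \cite{MS} for automorphic distributions; it yields (\ref{local}) below. Gao and Shen \cite{GS} proved that the maximizing measures of a non-trivial analytic potential over an analytic expanding circle map have entropy zero. As in their work, our dimension bound rests on analytic dependence on the past of an orbit. We need a uniform bound for approximate maxima, and obtain it by a counting argument.

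\section{Ergodic integrals and automorphic distributions}\label{autosec}

We let $G$ act on $\R\cup\{\infty\}$ in the usual way, and write $g'(u)$ for the derivative of $u\mapsto gu$. Let $U$, $H$, $V$ be the generators of the one parameter groups
\[
n_u\,,\qquad a_t=\begin{pmatrix}e^{-t/2}&0\\0&e^{t/2}\end{pmatrix},\qquad \bar n_y=\begin{pmatrix}1&0\\y&1\end{pmatrix}.
\]
The space $L^2(M)$ is the orthogonal sum of the eigenspaces of the Casimir operator $\square=-H^2-H-UV$. These are stable under $G$ and under complex conjugation. The positive eigenvalues are those of the Laplacian of the surface, so they obey Weyl's law. We always suppose that
\begin{equation}\label{hyp1}
\begin{gathered}
\text{$f\in C^\infty(M)$ is real, has mean zero, and has}\\
\text{no component with eigenvalue in $(0,\tfrac14]$\,.}
\end{gathered}
\end{equation}
For $\nu>0$, let $f_\nu$ be the component with eigenvalue $\frac14+\nu^2$. The difference $f-\sum f_\nu$ involves only non-positive eigenvalues. Its ergodic integrals are therefore $O(\log T)$, uniformly in $x$; see \cite{FF} or \cite[Theorems 1 and 2]{Rav}.

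The projection $f\mapsto f_\nu$ commutes with $G$, so Sobolev's inequality gives $\|f_\nu\|_{C^1}\leq C\nu^{-2k}\|\square^kf\|_{W^3}$ for every $k$. These norms thus decrease faster than any power of $\nu$. If $f$ is real analytic, then $\|\square^kf\|_{W^3}\leq C^{k+1}(2k)!$, and they decrease exponentially.

We now construct the cocycles of \cite{BF} by the method of \cite{Bu,Rav}. The function $F_\nu=(i\nu)^{-1}(H+\frac12+i\nu)f_\nu$ has real part $f_\nu$ and satisfies $(H+\frac12-i\nu)F_\nu=i\nu^{-1}UVf_\nu$. Hence
\[
P_t(x,u)\ =\ e^{(1/2-i\nu)t}\int_0^uF_\nu(xn_va_t)\,dv
\]
has the derivative
\begin{equation}\label{ode}
\partial_tP_t(x,u)\ =\ i\nu^{-1}e^{-(1/2+i\nu)t}\bigl(Vf_\nu(xn_ua_t)-Vf_\nu(xa_t)\bigr)\,.
\end{equation}
As $t\to+\infty$, $P_t$ converges uniformly on $M\times\R$ to a continuous function $\phi_\nu$, and $|P_0-\phi_\nu|\leq4\nu^{-1}\|Vf_\nu\|_\infty$. In particular $\sum\Re\phi_\nu(x,T)=I_T(x)+O(\log T)$. Each $\phi_\nu(\cdot,u)$ lies in the closed $G$-invariant subspace generated by $f_\nu$. We set
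\[
b_\nu\ =\ \max_x|\phi_\nu(x,1)|\ =\ O(\|f_\nu\|_{C^1})\,,\qquad \Lambda\ =\ \{\,\nu\mid b_\nu\neq0\,\}\,.
\]
For $\psi$ of class $C^1$ and $\phi$ continuous, $\int\psi\,d\phi$ is defined by integration by parts.

\begin{lem}\label{translem}
If $g\in G$ has no pole on $[s,u]$, then
\[
\phi_\nu(xg,u)-\phi_\nu(xg,s)\ =\ \int_s^ug'(v)^{-1/2-i\nu}\,d_v\phi_\nu(x,gv)\,.
\]
\end{lem}

\begin{proof}
Matrix multiplication gives $gn_va_t=n_{gv}\,a_{t+r(v)}\,\bar n_{y}$, with $r=-\log g'$ and $y=O(e^{-t})$. The left hand side is therefore the limit of
\[
e^{(1/2-i\nu)t}\int_s^uF_\nu(xn_{gv}a_{t+r(v)})\,dv\,.
\]
By (\ref{ode}) and the chain rule,
\[
\frac{d}{dv}P_{t+r(v)}(x,gv)\ =\ g'(v)^{1/2+i\nu}e^{(1/2-i\nu)t}F_\nu(xn_{gv}a_{t+r(v)})+O(e^{-t/2})\,.
\]
Substitute this into the integral, integrate by parts, and let $t\to\infty$.
\end{proof}

For $g\in\G$ and $x$ the identity coset, the lemma says that $\partial_u\phi_\nu(x,u)$ obeys the transformation law of an automorphic distribution, with parameter $2i\nu$ in the convention of \cite{MS}. Applying it to affine $g$, and then to $g$ near the identity, we find
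\begin{equation}\label{holder}
\begin{aligned}
|\phi_\nu(x,u)-\phi_\nu(x,s)|\ &\leq\ b_\nu\,|u-s|^{1/2},\\
|\phi_\nu(x,u)-\phi_\nu(x',u)|\ &\leq\ C(1+\nu)\,b_\nu\operatorname{dist}(x,x')^{1/2}\qquad(|u|\leq2)\,.
\end{aligned}
\end{equation}
If $\Lambda$ is empty, then $I_T=O(\log T)$ and the principal series plays no role. We exclude this:
\begin{equation}\label{hyp2}
\Lambda\ \neq\ \emptyset\,.
\end{equation}
When $f=\sum f_\nu$, this only excludes functions with bounded ergodic integrals, i.e., coboundaries. The exponent in (\ref{holder}) cannot be improved at any point:

\begin{lem}\label{rough}
If $\nu\in\Lambda$, then $\limsup_{u\to0^+}u^{-1/2}|\phi_\nu(x,u)|>0$ for every $x\in M$. In particular, $\phi_\nu(x,\cdot)$ is not constant on any interval.
\end{lem}

\begin{proof}
Suppose not, and let $z$ be a limit point of $xa_r$ as $r\to+\infty$. Since $\phi_\nu(xa_r,u)=e^{(1/2+i\nu)r}\phi_\nu(x,e^{-r}u)$, we get $\phi_\nu(z,u)=0$, hence $\phi_\nu(zn_u,1)=0$, for all $u\geq0$. Every forward horocycle orbit is dense in $M$ \cite{He}, so $b_\nu=0$.
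\end{proof}

Let $\T$ be the closure of the image of $t\mapsto(\nu t)_{\nu\in\Lambda}$ in $(\R/2\pi\Z)^\Lambda$. We use the same letter for a real number and for its image. Every half line is dense in the compact connected group $\T$. For $\theta=(\theta_\nu)\in\T$, define
\[
B_{x,\theta}(u)={\sum}_{\nu\in\Lambda}\Re\bigl(e^{i\theta_\nu}\phi_\nu(x,u)\bigr)\,,\qquad X_\theta(x)=B_{x,\theta}(1)\,,\qquad\sigma(\theta)=\|X_\theta\|_2\,.
\]
The characters $e^{\pm i\theta_\nu}$ are distinct and non-trivial, so
\begin{equation}\label{fourier}
\int_\T B_{x,\theta}(u)\,d\theta\ =\ 0\,,\qquad2\int_\T e^{-i\theta_\nu}B_{x,\theta}(u)\,d\theta\ =\ \phi_\nu(x,u)\,.
\end{equation}
An integration by parts in lemma \ref{translem}, as in \cite[\S4]{MS}, gives
\begin{equation}\label{local}
\begin{gathered}
B_{xg,\theta}(u)-B_{xg,\theta}(s)\ =\ \frac{B_{x,\theta'}(gu)-B_{x,\theta'}(gs)}{g'(s)^{1/2}}\ +\ O(|u-s|^{3/2})\,,\\
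\text{with}\ \ \theta'=\theta-\log g'(s)\,.
\end{gathered}
\end{equation}
The estimate is uniform as long as $g$, $s$, $u$ are bounded and the interval stays away from the pole. For affine $g$ there is no error. Thus, if $p_{s,u}\in G$ denotes the affine map sending $0,1$ to $s<u$,
\begin{equation}\label{affine}
B_{x,\theta}(p_{s,u}v)-B_{x,\theta}(s)\ =\ (u-s)^{1/2}\,B_{xp_{s,u},\,\theta+\log(u-s)}(v)\,.
\end{equation}
With $t=\log T$, this leads to the precise form of (\ref{moving}):
\begin{equation}\label{approx}
T^{-1/2}I_{uT}(x)\ =\ B_{xa_{-t},\,t}(u)+O(T^{-1/2}\log T)\qquad(0\leq u\leq1)\,.
\end{equation}
The $X_\theta$ have mean zero, and $\sigma(\theta)>0$. Indeed, if $X_\theta$ vanished, every $B_{x,\theta}$ would have period one. Then (\ref{affine}) would imply $X_{\theta+t}\to0$ as $t\to+\infty$, so all the $X_{\theta'}$ would vanish, contrary to (\ref{hyp2}) and (\ref{fourier}).

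\begin{thm}\label{main}
In addition to (\ref{hyp1}) and (\ref{hyp2}), suppose that either
\begin{itemize}
\item[{\rm a)}] $b_\nu=O(e^{-a\nu})$ for some $a>0$, as is the case when $f$ is real analytic or $\Lambda$ is finite; or
\item[{\rm b)}] $\Lambda$ is linearly independent over $\Q$, and each $f_\nu$, $\nu\in\Lambda$, generates an irreducible representation of $G$.
\end{itemize}
Then there are no constants $m_T\in\R$, $s_T>0$ for which $(I_T-m_T)/s_T$ converges in law, as $T\to\infty$, to a non-constant random variable. In particular, $I_T/\|I_T\|_2$ does not converge in law.
\end{thm}

Condition b) holds for every $f$ if the parameters $\nu$ of the surface, listed with multiplicity, are rationally independent.

Given $\theta\in\T$, we can let $T\to\infty$ in such a way that $\log T\to\theta$. Then $T^{-1/2}I_T$ tends to $X_\theta$ in law, and $I_T/\|I_T\|_2$ tends to $X_\theta/\sigma(\theta)$. By the convergence of types theorem, the existence of constants $m_T$, $s_T$ as above would imply that
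\begin{equation}\label{constant}
\text{the law of $X_\theta/\sigma(\theta)$ does not depend on $\theta\in\T$\,.}
\end{equation}
Our task is to refute (\ref{constant}). In doing so, we shall appeal repeatedly to a standard fact.

\begin{lem}\label{sublevel}
Let $I$ be a compact interval, and $\mathcal F\subset C^\infty(I)$ a compact family of real functions, none of which has a zero of infinite order. Then the orders of all zeros are bounded. If $k\geq1$ is a bound, the sets $\{|F|\leq\e\}$, $F\in\mathcal F$, can be covered by $O(1)$ intervals of length $O(\e^{1/k})$, uniformly in $F$.
\end{lem}

\begin{proof}
Compactness provides $k$, and also $c>0$ such that, on each subinterval of length $c$, each $F$ satisfies $|F^{(j)}|\geq c$ for some $j\leq k$. We may suppose $\e<c$, and hence $j\geq1$. If $|F|\leq\e$ at $j+1$ points of the subinterval, at mutual distance at least $h$, their divided difference shows that $c/j!\leq(j+1)\,\e\,h^{-j}$.
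\end{proof}

\section{The set of peaks}\label{peaksec}

Condition a) of theorem \ref{main} is in force here and in section \ref{topsec}. The present section does not use (\ref{constant}).

\begin{definition}
Let $A\geq1$ and $0<\delta\leq1$. A real number $s$ is an $(A,\delta)$-peak of $x\in M$ if there exists $\theta\in\T$ such that
\[
B_{x,\theta}(u)-B_{x,\theta}(s)\ \leq\ A\bigl(|u-s|+\delta^{1/2}\bigr)\qquad\text{for}\ \ |u-s|\leq1/A\,.
\]
\end{definition}

Note that $\theta$ may vary with $s$. According to (\ref{local}), if $s$ is an $(A,\delta)$-peak of $xg$, then $gs$ is an $(A',\delta)$-peak of $x$. For $|s|\leq2$ and $g$ in a small neighborhood of the identity, $A'$ depends only on $A$ and $f$.

\begin{thm}\label{peakthm}
For any $A\geq1$ and $\e>0$, the $(A,\delta)$-peaks of $x$ in $[-2,2]$ can be covered by $O(\delta^{-\e})$ intervals of length $\delta$, uniformly in $x$.
\end{thm}

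We first compare peaks with true maxima. Let $E(x,\theta)$ be the set on which the restriction of $B_{x,\theta}$ to $[0,1]$ is maximal. Let $N_j$ be the largest number of closed dyadic subintervals of $[0,1]$, of length $2^{-j}$, that are met by any one $E(x,\theta)$. If a closed subinterval meets $E(x,\theta)$, then by (\ref{affine}) the intersection is a rescaled copy of another such set. Therefore $N_{i+j}\leq N_iN_j$, just as for Furstenberg's galleries \cite{Fu2}, and there exists $d\geq0$ with
\begin{equation}\label{defd}
2^{dj}\ \leq\ N_j\ \leq\ 2^{dj+o(j)}\,.
\end{equation}

\begin{lem}\label{stable}
Theorem \ref{peakthm} holds with $O(\delta^{-d-\e})$ in place of $O(\delta^{-\e})$.
\end{lem}

\begin{proof}
By translation, it suffices to treat $[0,1]$. Fix $l$ with $N_l\leq2^{(d+\e)l}$. Since $M\times\T$ is compact and our intervals are closed, there exists $0<\eta<1$ such that each of the sets
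\[
\{\,s\in[0,1]\mid B_{x,\theta}(s)\geq{\max}_{[0,1]}B_{x,\theta}-\eta\,\}
\]
meets at most $N_l$ dyadic intervals of length $2^{-l}$. Cover $\T$ by finitely many sets of the form $\sum b_\nu|e^{i\theta_\nu}-e^{i\theta^0_\nu}|<\eta/3$, and consider the peaks $s$ whose $\theta$ lies in one of them. If $s$ and $u$ belong to an interval of length $r$, with $(3A/\eta)^2\delta\leq r\leq(\eta/3A)^2$, then
\[
B_{x,\theta^0}(u)-B_{x,\theta^0}(s)\ \leq\ \tfrac13\eta\,r^{1/2}+A(r+\delta^{1/2})\ \leq\ \eta\,r^{1/2}\,.
\]
Because of (\ref{affine}), those of our peaks which lie in a dyadic interval of length $r$ meet at most $N_l$ of its dyadic subintervals of length $2^{-l}r$. Iterate this over the allowed range of $r$.
\end{proof}

It remains to prove that $d=0$. The lemma confines the maxima of a whole family of paths to a set hardly larger than the largest single $E(x,\theta)$. We shall see that different paths cannot share many pairs of maxima. For $0<s<u\leq2$ and $y>-\frac12$, put
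\begin{equation}\label{Phi}
\begin{aligned}
\Phi_{s,u}(y)\ &=\ B_{x\bar n_{-y},\theta}(\bar n_yu)-B_{x\bar n_{-y},\theta}(\bar n_ys)\\
&=\ {\sum}_\nu\,\Re\Bigl(e^{i\theta_\nu}\int_s^u(1+yw)^{-1-2i\nu}\,d\phi_\nu(x,w)\Bigr)\,.
\end{aligned}
\end{equation}
The second expression comes from lemma \ref{translem}.

\begin{lem}\label{nonzero}
For all $x$, $\theta$, $s$, $u$, the function $\Phi_{s,u}$ is real analytic and does not vanish identically.
\end{lem}

\begin{proof}
For complex $y$ sufficiently close to a given real one, the integrals in (\ref{Phi}) are $O((1+\nu)b_\nu e^{a\nu/2})$. That proves analyticity. Expanding $(w+1/y)^{-1-2i\nu}$ by Taylor's formula, we obtain an asymptotic series $\Phi_{s,u}(y)\sim\sum_{k\geq0}y^{-1-k}Q_k(\log y)$ as $y\to+\infty$, with almost periodic coefficients
\[
Q_k(t)\ =\ {\sum}_\nu\,\Re\Bigl(e^{i\theta_\nu-2i\nu t}\binom{-1-2i\nu}{k}\int_s^uw^{-1-2i\nu-k}\,d\phi_\nu(x,w)\Bigr)\,.
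\]
An almost periodic function which tends to zero vanishes. If $\Phi_{s,u}\equiv0$, induction on $k$ therefore shows that all $Q_k$ vanish, and with them all the integrals in this formula. The polynomials in $1/w$ are dense in $C^1[s,u]$, so $\phi_\nu(x,\cdot)$ is constant on $[s,u]$. This contradicts lemma \ref{rough}.
\end{proof}

For the rest of this section we lift $G$ and $\G$ to $SL(2,\R)$, and fix a compact set $\mathcal K$ with $\G\mathcal K=SL(2,\R)$. Given $0<\rho<1$, we call a pair $(g,\theta)$ {\em $W$-rich at scale $\delta$} if there are two $\delta$-separated sets $S,S'\subset[\rho,1]$, of at least $W$ points each and at distance at least $\rho$ from one another, with the following property: $B_{\G g,\theta}$ is constant on $S\cup S'$, and nowhere exceeds this constant on the $\rho$-neighborhood of $S\cup S'$.

\begin{lem}\label{pencil}
For each $\rho$ there exists $\kappa>0$ with the following property. Suppose $g_1,\dots,g_R\in\mathcal K$ have second columns within $\delta$ of each other, and $\delta^\kappa$-separated first columns. If the $(g_i,\theta)$ are $W$-rich at scale $\delta$, all with the same $\theta$, then $RW^2=O(\delta^{-2d-\e})$ for every $\e>0$, uniformly in $\theta$ and the $g_i$.
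\end{lem}

\begin{proof}
Restrict the functions (\ref{Phi}) to $|y|\leq\frac14$, and let $x$, $\theta$, $s$, $u$ vary subject to $s\geq\rho/2$ and $u-s\geq\rho/2$. The resulting family is compact. By lemmas \ref{nonzero} and \ref{sublevel}, its zeros have order at most some $k\geq1$. We take $\kappa=1/(2k)$.

We may suppose $\delta$ is small. At the cost of a constant factor in $R$, we may also suppose that all the $g_1^{-1}g_i$ lie in a prescribed small neighborhood of the identity. The hypotheses on the columns then imply
\[
g_1^{-1}g_i\ =\ \bar n_{-y_i}\,p_i\,,
\]
with $p_i$ upper triangular and within $O(\delta)$ of the identity, and with the $y_i\in[-\frac14,\frac14]$ separated by a fixed multiple of $\delta^\kappa$. Put $x=\G g_1$, and let $S_i$, $S_i'$ be the sets attached to $(g_i,\theta)$. There are at least $RW^2$ triples $(i,s,u)$ with $s\in S_i$, $u\in S_i'$; by symmetry we need only count those with $s<u$. The images $s^*,u^*$ of $s,u$ under $g_1^{-1}g_i$ lie in $[\rho/2,2]$, at distance at least $\rho/2$. They are $(A,\delta)$-peaks of $x$, for a fixed $A$. By (\ref{holder}),
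\[
\Phi_{s^*,u^*}(y_i)\ =\ B_{\G g_i,\theta}(u)-B_{\G g_i,\theta}(s)+O(\delta^{1/2})\ =\ O(\delta^{1/2})\,.
\]
Lemma \ref{stable} places the pairs $(s^*,u^*)$ in $O(\delta^{-2d-\e})$ squares of side $\delta$. Within one square, $\Phi_{s^*,u^*}$ varies by $O(\delta^{1/2})$. The $y_i$ which contribute to this square thus lie in a single set $\{|\Phi|\leq C\delta^{1/2}\}$, hence in $O(1)$ intervals of length $O(\delta^\kappa)$. So only $O(1)$ indices $i$ contribute, each with $O(1)$ pairs $(s,u)$.
\end{proof}

\noindent{\it Proof\/} of theorem \ref{peakthm}. Suppose $d>0$. We choose a power $q$ of $2$ with $q^d>5$, put $\rho=1/q$, and fix integers $m\geq3/\kappa$ and $K>(2m+1)/(2d)$. The integer $L$ will tend to infinity, and
\[
J\ =\ (2K+m+1)L\,,\qquad\delta\ =\ q^{-mL}\,.
\]
By (\ref{defd}), some $E=E(x,\theta)$ meets at least $q^{dJ}$ of the closed $q$-adic subintervals of $[0,1]$ of length $q^{-J}$. The $q$-adic intervals which meet $E$ form a tree. Those of length $q^{-j}$ are its nodes of depth $j$, and those of depth $J$ its leaves. Again by (\ref{defd}), there exists $D=q^{o(L)}$ such that no node has more than $Dq^{di}$ descendants in the $i$-th generation, for any $i\leq J$.

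We begin by locating many rich pairs. Call a node of depth $j$ {\em heavy} if it contains at least $q^{d(J-j)}/(2(J+1)D)$ leaves. The other nodes contain at most $\frac12q^{dJ}$ leaves altogether, and we discard these leaves. A heavy node has at least $q^{di}/(2(J+1)D^2)$ descendants of the $i$-th generation in the original tree, for $i\leq J-j$.

Say that a remaining leaf {\em forks} at depth $j$ if its ancestor of depth $j+1$ has at least five heavy siblings on its right. Otherwise that ancestor is one of the five rightmost heavy children of its parent. The number of leaves which do not fork at any of $L$ given consecutive depths is therefore at most $D^2\,5^Lq^{d(J-L)}=o(q^{dJ})$. By the pigeonhole principle, there are depths
\[
j_i\ \in\ [\,2iL,(2i+1)L\,)\,,\qquad0\leq i\leq K\,,
\]
such that at least $q^{dJ}/(4L^{K+1})$ leaves fork at all of them. From each node of depth $j_K$ that contains such a leaf we select one, and we let $\mathcal S$ be the set of left endpoints of the selected leaves. Then
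\begin{equation}\label{lower}
\#\mathcal S\ \geq\ q^{dj_K-o(L)}\ \geq\ q^{2dKL-o(L)}\,.
\end{equation}
Write $x=\G g$ and $t_i=j_i\log q$. For $s\in\mathcal S$, choose decompositions
\[
g\,n_s\,a_{t_i}\ =\ \gamma_i(s)\,g_i(s)\,,\qquad\gamma_i(s)\in\G\,,\quad g_i(s)\in\mathcal K\,.
\]
Each pair $(g_i(s),\theta-t_i)$ is $W$-rich at scale $\delta$, with $W=\delta^{-d}q^{-o(L)}$. To see this, take the second and the fourth of the five heavy siblings, intersect them with $E$, rescale by $v\mapsto q^{j_i}(v-s)$ as in (\ref{affine}), and pass to maximal $\delta$-separated subsets.

Next we bound $\#\mathcal S$ from above, by reconstructing the elements
\[
\xi_i\ =\ \gamma_{i-1}^{-1}\gamma_i\ =\ g_{i-1}\,a_{t_i-t_{i-1}}\,g_i^{-1}\ \in\ \G\qquad(1\leq i\leq K)
\]
in decreasing order of $i$. Prescribe the second column of $g_K(s)$ to within a small multiple of $\delta$; there are $O(\delta^{-2})$ ways to do so. Suppose $\xi_{i+1},\dots,\xi_K$ have been prescribed as well. With $t=t_K-t_i$, their product $\xi=g_ia_tg_K^{-1}$ has norm $O(e^{t/2})$, and the second column of $g_i$ is obtained from that of $g_K$ by applying $e^{-t/2}\xi$. The second columns of all the $g_i(s)$ in question thus lie within $\delta$ of each other. By lemma \ref{pencil}, their first columns can be covered by $q^{o(L)}$ discs of radius $\delta^\kappa\leq q^{-3L}$.

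If the first columns of $g_i(s)$ and $g_i(s')$ lie in the same disc, the bounded matrix $h=g_i(s')^{-1}g_i(s)$ has lower left entry $O(q^{-3L})$. Since $r=t_i-t_{i-1}$ lies between $0$ and $3L\log q$, the element
\[
\xi_i(s')\,\xi_i(s)^{-1}\ =\ g_{i-1}(s')\,a_r\,h\,a_{-r}\,g_{i-1}(s)^{-1}
\]
is bounded. As $\G$ is discrete, this leaves $q^{o(L)}$ possibilities for $\xi_i$. In total, $(\xi_1,\dots,\xi_K)$ takes at most $\delta^{-2}q^{o(L)}$ values. Finally, consider the identity
\[
\gamma_i(s')^{-1}\gamma_i(s)\ =\ g_i(s')\,n_{q^{j_i}(s-s')}\,g_i(s)^{-1}\,.
\]
For $i=0$ it shows that $\gamma_0$ takes $O(q^L)$ values. For $i=K$ it shows that each value of $\gamma_K=\gamma_0\xi_1\cdots\xi_K$ is shared by $O(1)$ points of $\mathcal S$. Hence $\#\mathcal S\leq q^{(2m+1)L+o(L)}$, which contradicts (\ref{lower}) and the choice of $K$. Thus $d=0$, and the theorem follows from lemma \ref{stable}.\hfill$\square$

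\section{The top of the distribution}\label{topsec}

We now assume (\ref{constant}), still under condition a), and aim for a contradiction. The maximum $c_*>0$ of $X_\theta/\sigma(\theta)$ does not depend on $\theta$. The function
\[
Y(x,\theta)\ =\ c_*-X_\theta(x)/\sigma(\theta)
\]
is non-negative and has a zero for each $\theta$, and the volume of $\{Y(\cdot,\theta)\leq\e\}$ is independent of $\theta$.

Although $Y$ is only H\"older continuous in $x$, it is smooth along the one parameter group
\[
h_y\,u\ =\ \frac u{u+e^y(1-u)}\,,\qquad h_y'(0)=e^{-y}\,,\quad h_y'(1)=e^{y}\,,
\]
which fixes $0$ and $1$. Indeed, by lemma \ref{translem},
\[
X_{\theta+t}(xh_y)\ =\ {\sum}_\nu\,\Re\Bigl(e^{i\theta_\nu+i\nu t}\int_0^1h_{-y}'(w)^{1/2+i\nu}\,d\phi_\nu(x,w)\Bigr)\,,
\]
and by the orthogonality of the eigenspaces,
\begin{equation}\label{variance}
\sigma(\theta)^2\ =\ \text{const}+\tfrac12\,{\sum}_\nu\Re\bigl(e^{2i\theta_\nu}R_\nu\bigr)\,,\qquad R_\nu=\int_M\phi_\nu(x,1)^2\,dx\,.
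\end{equation}
Because of a), $Y(xh_y,\theta+t)$ is real analytic in $(y,t)$, and all its derivatives depend continuously on $(x,\theta)$. We write $\partial^iY$ for the $i$-th derivative along $h_y$. By (\ref{holder}), each $\partial^iY$ is H\"older continuous of index $\frac12$ in $x$.

For $z\in M$, the map $(s,u,y)\mapsto zp_{s,u}h_y$ is a chart near $(0,1,0)$. Given a small $r_0>0$, we cover $M$ by finitely many such charts, with $|s|,|u-1|,|y|\leq r_0$. An {\em $\e$-tube} is the part of a chart in which $(s,u)$ is confined to a square of side $\e^2$.

\begin{lem}\label{tubes}
For every $\eta>0$, the set of all $x$ such that $Y(x,\theta)\leq\e$ for some $\theta$ can be covered by $O(\e^{-\eta})$ $\e$-tubes.
\end{lem}

\begin{proof}
By (\ref{affine}), $B_{x,\theta}(u)-B_{x,\theta}(s)\leq c_*(u-s)^{1/2}\sigma(\theta+\log(u-s))$ for all $s<u$. Near $u-s=1$ the right hand side is a Lipschitz function of $u-s$, uniformly in $\theta$. If $Y(x,\theta)\leq\e$, it follows that
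\begin{equation}\label{ends}
B_{x,\theta}(1+v)-B_{x,\theta}(1)\ \leq\ C(|v|+\e)\,,\qquad-B_{x,\theta}(v)\ \leq\ C(|v|+\e)
\end{equation}
for $|v|\leq\frac12$. Now write $x=zp_{s,u}h_y$. For a fixed $A$, the number $u$ is then an $(A,\e^2)$-peak of $z$, and so is $s$ when $f$ is replaced by $-f$. Apply theorem \ref{peakthm} to $f$ and to $-f$.
\end{proof}

This lemma lets us read off the order of vanishing along $h_y$ from the law of $Y$. For $1\leq j\leq\infty$, let $Z_j\subset M\times\T$ be the closed set on which $\partial^iY=0$ for all $0\leq i<j$.

\begin{lem}\label{order}
If $Z_j$ is non-empty, it projects onto $\T$.
\end{lem}

\begin{proof}
We know this for $j=1$, and the case $j=\infty$ follows from the others by compactness. Suppose $2\leq j<\infty$ and $(z,\theta_0)\in Z_j$. Then
\[
Y(zp_{s,u}h_y,\theta_0)\ =\ O\bigl(|s|^{1/2}+|u-1|^{1/2}+|y|^j\bigr)\,,
\]
so the volume of $\{Y(\cdot,\theta_0)\leq\e\}$ is at least a multiple of $\e^{4+1/j}$. If some $\theta$ lies outside the projection, the functions $y\mapsto Y(xh_y,\theta)$, $x\in M$, have only zeros of order at most $j-1$. By lemmas \ref{sublevel} and \ref{tubes}, $\{Y(\cdot,\theta)\leq\e\}$ has volume $O(\e^{4-\eta+1/(j-1)})$ for every $\eta>0$. But the two volumes are equal.
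\end{proof}

\begin{lem}\label{curve}
There exist $(x,\theta)\in M\times\T$ and a continuous real function $y(t)$ such that $Y(xh_{y(t)},\theta+t)=0$ for all $t\geq0$.
\end{lem}

\begin{proof}
By compactness there is a largest $k\leq\infty$ with $Z_k\neq\emptyset$. To each $\omega=(x,\theta)\in Z_k$ we attach a function $\Psi_\omega$ on an interval $[-t_0,t_0]$. If $k=\infty$, we take $t_0=1$ and $\Psi_\omega(t)=Y(x,\theta+t)$. If $k<\infty$, then $|\partial^kY|$ is bounded below on $Z_k$. We choose $r_0$ so that $|\partial^kY(xh_y,\theta+t)|$ remains bounded below for $|y|,|t|\leq2r_0$. For some $t_0\leq r_0$ independent of $\omega$, and for $|t|\leq t_0$, the equation $\partial^{k-1}Y(xh_y,\theta+t)=0$ then has a solution $y_\omega(t)\in(-r_0,r_0)$, and no other in $[-2r_0,2r_0]$. We put
\[
\Psi_\omega(t)\ =\ {\sum}_{0\leq i<k}\ \partial^iY(xh_{y_\omega(t)},\theta+t)^2\,.
\]
In either case the $\Psi_\omega$ are real analytic and form a compact family in $C^\infty[-t_0,t_0]$.

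We claim that one of them vanishes identically. For each $t\in[0,t_0]$, lemma \ref{order} provides a point $x_t$ with $\omega_t=(x_t,t)\in Z_k$. If $x_t$ and $x_{t'}$ lie in the same $\e$-tube, then $x_{t'}$ is within $O(\e^2)$ of $x_th_y$, for some $|y|\leq2r_0$. This implies
\begin{equation}\label{small}
\Psi_{\omega_t}(t'-t)\ =\ O(\e)\,.
\end{equation}
Indeed, if $k=\infty$, analyticity gives $Y(x_{t'}h_{-y},t')=0$, and $x_{t'}h_{-y}$ is within $O(\e^2)$ of $x_t$. If $k<\infty$, we have $\partial^iY(x_th_y,t')=O(\e)$ for all $i<k$; the case $i=k-1$ yields $y=y_{\omega_t}(t'-t)+O(\e)$, and (\ref{small}) follows. Were the claim false, lemma \ref{sublevel} would confine the $t'$ belonging to any one tube to a set of measure $O(\e^\alpha)$, for a fixed $\alpha>0$. Lemma \ref{tubes} would then give $t_0=O(\e^{\alpha-\eta})$, which is absurd for $\eta<\alpha$.

Now let $\Psi_\omega\equiv0$, with $\omega=(x,\theta)$. If $k=\infty$, analyticity in $t$ proves the lemma, with $y(t)=0$. If $k<\infty$, the arc $(xh_{y_\omega(t)},\theta+t)$ lies in $Z_k$. Let $\omega'$ be its point with parameter $t_0/2$. By uniqueness, $y_{\omega'}(t)=y_\omega(t+t_0/2)-y_\omega(t_0/2)$ for small $t$. So $\Psi_{\omega'}$ vanishes near zero, hence identically. We can thus prolong the arc indefinitely, in steps of $t_0/2$.
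\end{proof}

We apply (\ref{ends}), with $\e=0$, along the curve of lemma \ref{curve}. We then return from $xh_{y(t)}$ to $x$ by means of (\ref{local}), at the fixed points $0$ and $1$. The outcome, for each $t\geq0$, is
\begin{equation}\label{persist}
\liminf_{v\to0^+}\frac{B_{x,\,\theta+t+y(t)}(v)}{v^{1/2}}\ \geq\ 0\,,\qquad\limsup_{v\to0^+}\frac{B_{xn_1,\,\theta+t-y(t)}(v)}{v^{1/2}}\ \leq\ 0\,.
\end{equation}
At least one of the continuous functions $t\pm y(t)$ is unbounded above, and so has dense image in $\T$. The two cases are alike, and we take it to be $t+y(t)$. By (\ref{holder}), the functions $\theta'\mapsto v^{-1/2}B_{x,\theta'}(v)$ are uniformly bounded and equicontinuous. Any uniform limit of them, as $v\to0^+$, is non-negative by (\ref{persist}) and has mean zero by (\ref{fourier}), so it vanishes. They therefore tend to zero uniformly, and (\ref{fourier}) gives $\phi_\nu(x,v)=o(v^{1/2})$ for all $\nu\in\Lambda$. This contradicts lemma \ref{rough}, and proves theorem \ref{main} in case a).

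\section{Smooth functions}\label{smoothsec}

We no longer assume exponential decay of the $b_\nu$. The case already proved has the following consequence.

\begin{cor}\label{generic}
In the space of functions satisfying (\ref{hyp1}), with the $C^\infty$ topology, the conclusion of theorem \ref{main} holds outside the zero set of a non-zero continuous polynomial. In particular it holds on an open dense set.
\end{cor}

\begin{proof}
For real $t$, the moment $m_k(f,t)=\int X_t^k\,dx$ of (\ref{moving}) is a continuous homogeneous polynomial in $f$. Functions satisfying (\ref{hyp2}) exist \cite{FF,BF}; let $f^0$ be a component $f_\nu$, $\nu\in\Lambda$, of one of them. We have refuted (\ref{constant}) for $f^0$. Compactly supported laws are determined by their moments, so for some $k$ the continuous function $m_k(f^0,t)/m_2(f^0,t)^{k/2}$ is not constant, nor is its square. For a suitable $t$, the polynomial
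\[
m_k(f,t)^2\,m_2(f,0)^k-m_k(f,0)^2\,m_2(f,t)^k
\]
is thus non-zero at $f^0$. Wherever it is non-zero, (\ref{hyp2}) holds and (\ref{constant}) fails.
\end{proof}

\noindent{\it Proof\/} of theorem \ref{main} in case b). In view of case a), we may suppose $\Lambda$ is infinite. We first show that the numbers $R_\nu$ in (\ref{variance}) are non-zero. Let $\mathcal V\neq0$ be the closed span in $L^2(M)$ of the functions $\phi_\nu(\cdot,u)$, $u\in\R$. By lemma \ref{translem}, translation by $g$ maps an increment $\phi_\nu(\cdot,u)-\phi_\nu(\cdot,s)$ into $\mathcal V$ when $[s,u]$ avoids the pole of $g$. Continuity and additivity remove the restriction. So $\mathcal V$ is $G$-invariant, and by irreducibility it contains $f_\nu$. If $R_\nu=0$, the affine case of lemma \ref{translem} shows that the square of every increment has integral zero. By polarization, the bilinear form $\int\varphi\psi\,dx$ then vanishes on $\mathcal V$. That is impossible, since $f_\nu$ is real and non-zero.

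Now assume (\ref{constant}), and define $c_*$ as before. The group $\T$ is the full product of circles. For each $\theta$ there is an $x$ such that the non-negative function $\theta'\mapsto c_*\sigma(\theta')-X_{\theta'}(x)$ vanishes at $\theta$. Its partial derivatives vanish there too:
\begin{equation}\label{critical}
\Im\bigl(e^{i\theta_\nu}\phi_\nu(x,1)-w\,e^{2i\theta_\nu}R_\nu\bigr)\ =\ 0\,,\qquad w=\frac{c_*}{2\sigma(\theta)}\,.
\end{equation}
Here $w$ lies in a compact interval $I\subset(0,\infty)$. For fixed $(x,w)\in M\times I$, the left hand side is a non-zero trigonometric polynomial of degree two in $\theta_\nu$, so its zeros have order at most four. Select $29$ elements of $\Lambda$. By (\ref{holder}), $M\times I$ can be covered by $O(\e^{-7})$ sets on which $w$ and the selected $\phi_\nu(x,1)$ vary by at most $\e$. On each of these sets, (\ref{critical}) and lemma \ref{sublevel} confine every selected $\theta_\nu$ to a set of measure $O(\e^{1/4})$. The torus of dimension $29$ therefore has measure $O(\e^{29/4-7})$ for all $\e>0$, a contradiction.\hfill$\square$
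\bigskip

When one asks for convergence of the whole path, no additional hypothesis is needed. We use Ratner's theorem \cite{Ra} in the following form. An ergodic self-joining of the horocycle flow on $M$ is either the product measure, or has support $\{(\G g,\G\gamma gn_s)\mid g\in G\}$, for some $s\in\R$ and some $\gamma$ in the commensurator of $\G$. The commensurator is countable.

\begin{thm}\label{functional}
For every $f$ satisfying (\ref{hyp1}) and (\ref{hyp2}), the processes $I_{uT}/\|I_T\|_2$, $0\leq u\leq1$, fail to converge in the sense of finite dimensional distributions.
\end{thm}

\begin{proof}
Otherwise, by (\ref{approx}), the law of the path $B_{x,\theta}/\sigma(\theta)$ on $[0,1]$ is independent of $\theta$. Taking variances, we see that $\sigma(\theta+\log u)/\sigma(\theta)$ is independent of $\theta$ for $0<u\leq1$. Evaluation at a maximum and at a minimum of $\sigma$ shows that this ratio is one, so $\sigma$ is constant. By (\ref{affine}), the law of $B_{x,\theta}$ in $C(\R)$ is now independent of $\theta$, and so is its support $\{B_{x,\theta}\mid x\in M\}$.

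For each real $t$, the set $\{(x,x')\mid B_{x,0}=B_{x',t}\}$ is consequently non-empty. It is compact and invariant under the diagonal horocycle flow. It thus carries an ergodic measure, which is a joining by unique ergodicity \cite{Fu}. This is not the product measure, because $X_0$ is not constant. Hence $B_{\G g,0}=B_{\G\gamma gn_s,t}$ for all $g$, with $\gamma$ and $s$ depending on $t$.

Fix $\nu\in\Lambda$. Uncountably many $t$ share the same $\gamma$, and we choose two of them with $e^{i\nu t}\neq e^{i\nu t'}$. For a certain $s$, we then have $B_{x,t}=B_{xn_s,t'}$ for all $x$. Replacing $x$ by $xa_r$ and rescaling, we get $B_{x,t+r}=B_{xn_{se^{-r}},\,t'+r}$. If $r\to+\infty$ in such a way that $r\to\theta$ in $\T$, this becomes $B_{x,\theta+t}=B_{x,\theta+t'}$. As $\theta$ is arbitrary, (\ref{fourier}) forces $\phi_\nu=0$, a contradiction.
\end{proof}

\section{Final remarks}

The subsequential limit laws of $I_T/\|I_T\|_2$ are exactly the laws of the $X_\theta/\sigma(\theta)$. Since $\T$ is connected, there are uncountably many of them in the situation of theorem \ref{main}. When $\Lambda$ has one element, $\T$ is a circle on which the normalized moments are analytic, and each law occurs for only finitely many $\theta$. The laws need not be pairwise distinct. If such an $f$ changes sign under an orientation preserving isometry of the surface, antipodal points of the circle give the same law.

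The eigenvalue $\frac14$ cannot simply be admitted in (\ref{hyp1}). It carries no oscillation, and it does produce limit distributions \cite[Theorem 4]{Rav}.

Any smooth function which satisfies (\ref{hyp1}) and (\ref{hyp2}), and yet has a non-degenerate limit law, must meet three conditions. Its coefficients $b_\nu$ do not decay exponentially, it lies in the zero set of corollary \ref{generic}, and the parameters $\nu$ of the surface are repeated or rationally dependent. We have not excluded such functions. The obstacle is that $\Phi_{s,u}$ or $Y$ might then vanish to infinite order without vanishing identically.

\end{document}
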